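\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ques}{Question}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jj}{\mathcal{J}}

\begin{document}

\title[Quotients and unique spreading models]{On quotients of spaces with no $\ell_p$ or $c_0$ spreading model and the unique spreading model problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Argyros and Beanland proved that a separable Banach space with no $\ell_1$ spreading model is a quotient of a space with no $\ell_p$ or $c_0$ spreading model. We remove the separability assumption. We also determine exactly when the larger space can have, in addition, a unique spreading model.

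In particular, we construct a reflexive space with a symmetric basis which contains no $\ell_p$ or $c_0$ and is its own unique spreading model. This answers a question of S.A. Argyros in the negative.
\end{abstract}

\maketitle

\section{Introduction}

A bounded sequence $\bx=(x_l)$ in a real infinite dimensional Banach space $X$ is called \emph{good} if for every $a=(a_i)_{i=1}^d\in c_{00}$ the limit
$$|a|_{\bx}=\lim_{\substack{l_1\to\infty\\ l_1<\dots<l_d}}\Big\|\sum_{i=1}^d a_ix_{l_i}\Big\|$$
exists. The seminorm $|\cdot|_\bx$ is the \emph{spreading model} of $\bx$. The space $X$ \emph{admits an $\ell_p$ (or $c_0$) spreading model} if some $|\cdot|_\bx$ is equivalent to the norm of $\ell_p$, $1\le p<\infty$ (or of $c_0$). E. Odell and Th. Schlumprecht \cite{OS} constructed a space with a normalized 1-unconditional basis that admits none of these. S.A. Argyros and K. Beanland \cite{AB} showed that every separable space with no $\ell_1$ spreading model is a quotient of a space admitting none of them. Our first result is their dichotomy without the separability hypothesis.

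\begin{thm}\label{all}
For a Banach space $X$ of any density, exactly one of the following holds:
\begin{enumerate}
\item $X$ admits an $\ell_1$ spreading model.
\item $X$ is a quotient of a space $Y$ of the same density which admits no $\ell_p$ or $c_0$ spreading model.
\end{enumerate}
\end{thm}

There are two natural ways to strengthen (2). No spreading model of the space of \cite{OS} even \emph{contains} $\ell_p$ or $c_0$, and one may ask the same of $Y$. One may also ask that $Y$ have only one spreading model. Let $SP_w(Y)$ be the set of spreading models of good normalized weakly null sequences in $Y$. We say that $E$ is the \emph{unique spreading model} of $Y$ if $Y$ does not contain $\ell_1$ and every member of $SP_w(Y)$ is equivalent to $E$. The first condition rules out certain Lorentz spaces $d(w,1)$; see \cite{DOS}.

Argyros asked whether a unique spreading model must be equivalent to $\ell_p$ or $c_0$. The question appears in \cite{AOST}, where the answer is shown to be positive if the equivalence constants are uniform, or if $1$ is in the Krivine set of the spreading model. In \cite{DOS} it is answered positively under hypotheses on dual spaces. It is posed for reflexive spaces in \cite[Problem 4]{DLT} and is listed as open in \cite[Problem 1]{AM}. We know of no later solution. Our main theorem gives a negative answer and identifies the quotients of the counterexamples. Write $\one_n=e_1+\dots+e_n$ and
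$$\varphi_X(n)=\sup\{|\one_n|_\bx:\ \bx \text{ is good and weakly null in } X,\ |e_1|_\bx\le1\}\le n.$$

\begin{thm}\label{main}
For a Banach space $X$ of any density, exactly one of the following holds:
\begin{enumerate}
\item $X$ contains $\ell_1$, or $\varphi_X(n)=n$ for all $n$.
\item $X$ is a quotient of a space $Y$ with a unique spreading model $E$ that is not equivalent to $\ell_1$.
\end{enumerate}
In case (2) one can take $Y$ of the same density as $X$, and $E$ a reflexive space with a symmetric basis which contains no $\ell_p$ or $c_0$ and is its own unique spreading model.
\end{thm}

For example, (2) holds for every space of nontrivial type and for $c_0(\Gamma)$. The hypothesis of Theorem \ref{all} alone does not suffice for either strengthening. Proposition \ref{sharp} gives a separable space $X_0$ with no $\ell_1$ spreading model such that every space mapping onto $X_0$ has a spreading model containing $\ell_1$.

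Along the way we find which boundedly complete symmetric bases are unique spreading models. A symmetric norm is \emph{submultiplicative} if $\|a\otimes b\|\le C\|a\|\|b\|$ for some $C$, where $a\otimes b$ is the family $(a_ib_j)_{i,j}$ listed in any order.

\begin{thm}\label{which}
A space $E$ with a boundedly complete symmetric basis is the unique spreading model of some reflexive space if and only if its norm is submultiplicative.
\end{thm}

The proof of Theorem \ref{main} has three steps. First, we measure the variations of $X$-valued paths in an auxiliary sequence space $F$. This gives a space $Y$ that maps onto $X$. Its definition is a vector valued and transfinite form of the interpolation spaces of Pisier and Xu \cite{PX}, with a general outer norm in the manner of \cite{DFJP}. The quotient map and the norm $V_1$ below are as in \cite{AT,AB}. Second, for a submultiplicative $E$ we build a space $F$ whose unique spreading model is $E$. This combines the layered norm of \cite[Section 2]{AOST} with saturation under constraints, which originates in work of Odell and Schlumprecht (see \cite{OS2}) and which we use in a form close to the increasing weights of Argyros and Motakis \cite{AM}. Third, we choose $E$ and $F$ simultaneously so that the two constructions match.

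The three steps occupy Sections 2, 3 and 4, which end with the proofs of Theorems \ref{all}, \ref{which} and \ref{main} respectively. The space $X_0$ is in Section 5.

\section{Spaces having $X$ as a quotient}

For a family of scalars $w$ and a set $A$, let $Aw$ be the restriction of $w$ to $A$. Put $S_n(w)=\sup_{|A|\le n}\|Aw\|_1$, and let $w^*$ be the nonincreasing rearrangement of $|w|$. Symmetric norms are taken to be invariant under permutations and changes of sign. A 1-unconditional norm on $c_{00}$ is extended to all sequences by $\|w\|=\sup_N\|[1,N]w\|\le\infty$. The extension is lower semicontinuous under coordinatewise convergence. The norm is boundedly complete when $\|w\|<\infty$ implies $\|[N,\infty)w\|\to0$, and in that case it satisfies the dominated convergence theorem.

We use the following standard facts \cite{BL,LT}.
\begin{itemize}
\item By Ramsey's theorem, every bounded sequence has a good subsequence. Countably many seminorms can be treated at once.
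\item If $\bx$ is good and weakly null, then $|Aa|_\bx\le|a|_\bx$ for every $A$. Moreover, either $|\cdot|_\bx$ is equivalent to $\ell_1$ or $|\one_d|_\bx=o(d)$.
\item By Rosenthal's theorem, in a space not containing $\ell_1$ every bounded sequence has a subsequence whose differences $x_{2l}-x_{2l-1}$ are weakly null. Passing to differences preserves $\ell_p$ and $c_0$ spreading models.
\end{itemize}

Fix a 1-unconditional norm $\|\cdot\|_F$ on $c_{00}$ with $\|e_k\|_F=1$. Fix also positive numbers $(c_i)_{i\ge0}$ with $\sum c_i<\infty$ and $2^ic_i\to\infty$. For $u=(u_i)_{i\ge0}$ put
$$(Tu)_k=\sum_{i\ge0}\frac{c_i|u_i|}{(1+|k-i|)^2}\quad(k\ge1),\qquad \|u\|_L=\|Tu\|_F.$$
The kernel is there to make shifts bounded on $L$, which we need in Section 4. Clearly
\begin{equation}\label{L}
\tfrac14\sup_ic_i|u_i|\le\|u\|_L\le3\sum_ic_i|u_i|.
\end{equation}
In the rest of this section $F$ is boundedly complete. Dominated convergence then holds in $L$ as well.

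\begin{defn}\label{defY}
Let $\Gamma$ be an infinite ordinal and $(\xi_\gamma)_{\gamma<\Gamma}$ a family in the unit sphere of $X$. For $y\in c_{00}(\Gamma)$ let $Qy=\sum_\gamma y(\gamma)\xi_\gamma$ and
$$V_n(y)=\sup\sum_{j=1}^n\|QI_jy\|,$$
where the supremum is over pairwise disjoint, possibly empty, intervals $I_j$ of $\Gamma$. The space $Y$ is the completion of $c_{00}(\Gamma)$ under the norm $\|y\|=\|(V_{2^i}(y))_{i\ge0}\|_L$.
\end{defn}

Each $V_n$ is a norm, $V_n$ is nondecreasing in $n$, and $V_n/n$ is nonincreasing. With $\kappa=\|(1,1,\dots)\|_L$ we have $\kappa\|QIy\|\le\|y\|$ for every interval $I$, and $\|e_\gamma\|=\kappa$. So if $(\xi_\gamma)$ is dense in the sphere, then $\kappa Q$ is a quotient map of $Y$ onto $X$. If moreover $\Gamma$ is the density of $X$, then $Y$ has the same density.

Call a bounded sequence $\by=(y_l)$ in $c_{00}(\Gamma)\subset Y$ \emph{regular} if it is good, if $(QIy_l)_l$ is weakly null for every interval $I$, and if the following limits exist for all $a$, $n$ and $I$:
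$$W_n(a)=\lim V_n\Big(\sum_ia_iy_{l_i}\Big),\quad |a|_I=\lim\Big\|\sum_ia_iQIy_{l_i}\Big\|,\quad \rho(I)=\lim_lV_1(Iy_l).$$
The union of the supports is a countable well-ordered set, so only countably many intervals matter. Hence every weakly null sequence in $c_{00}(\Gamma)$ has a regular subsequence. If $X$ does not contain $\ell_1$, then every bounded sequence in $c_{00}(\Gamma)$ has a subsequence with regular differences.

For a regular sequence put
$$|a|_W=\|(W_{2^i}(a))_i\|_L,\qquad b_n=W_n(e_1)/n.$$
The sequence $b=(b_n)$ is nonincreasing. It tends to zero by \eqref{L}, since $2^ic_i\to\infty$. If $b_1=0$, then $|\cdot|_W=0$.

\begin{lem}\label{split}
For every regular $\by$ there is a good sequence $\bu$ in $F$, with successive finite supports, such that
$$\max\{|a|_W,|a|_\bu\}\le|a|_\by\le|a|_W+|a|_\bu\qquad(a\in c_{00}).$$
\end{lem}

\begin{proof}
Let $\pi(y)=T(V_{2^i}(y))_i$. Each coordinate $\pi_k$ of $\pi$ is a seminorm, and $\|y\|=\|\pi(y)\|_F$. Fix $a$ and write $y=\sum_ia_iy_{l_i}$. By \eqref{L} and dominated convergence, $\pi(y)$ tends coordinatewise to $w=T(W_{2^i}(a))_i$. In particular $\pi(y_l)$ tends coordinatewise to some $v$. We have $\|v\|_F<\infty$ and $0\le w\le\|a\|_1v$.

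Pass to a subsequence so that $\pi(y_l)=v+u_l+r_l$, where $\bu=(u_l)$ is good with successive finite supports and $\|r_l\|_F\to0$. For each $k$, at most one $u_{l_i}(k)$ is nonzero. The triangle inequality for $\pi_k$ therefore gives
$$\Big|\pi_k(y)-\sum_i|a_i|u_{l_i}(k)\Big|\le\sum_i|a_i|\big(v_k+|r_{l_i}(k)|\big).$$
Consider the vector $\pi(y)-w-\sum_i|a_i|u_{l_i}$. Its first $N$ coordinates tend to zero, and the rest of it has norm at most $2\|a\|_1\|(N,\infty)v\|_F+o(1)$. As $F$ is boundedly complete, this vector tends to zero in norm. Thus
$$|a|_\by=\lim\Big\|w+\sum_i|a_i|u_{l_i}\Big\|_F.$$
The upper estimate follows. For the lower estimates, restrict to $[1,N]$ and to $(N,\infty)$, and let $N\to\infty$.
\end{proof}

For $1<p<\infty$ we say that $X$ has property $(U_p)$ if there is $C_X$ such that
$$|a|_\bx\le C_X\|a\|_p|e_1|_\bx$$
for every good weakly null $\bx$ in $X$. Let $R_n(w)=\sup\sum_{j=1}^n\|B_jw\|_p$, where the supremum is over pairwise disjoint sets $B_j$.

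\begin{lem}\label{variation}
Let $\by$ be regular.
\begin{itemize}
\item[(a)] If $b_1>0$, there is $\delta>0$ such that $W_n(a)\ge\delta S_n(a)$ for all $n$ and $a$.
\item[(b)] If $X$ admits no $\ell_1$ spreading model, then $W_1(\one_d)=o(d)$.
\item[(c)] If $X$ has $(U_p)$, then $W_n(a)\le(3C_X+2)R_n(a\otimes b)$ for all $n$ and $a$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\rho(\{\gamma\})=0$ for every $\gamma$, since $y_l(\gamma)\xi_\gamma$ is weakly null. For disjoint intervals,
\begin{equation}\label{rho}
\sum_{j=1}^n|e_1|_{I_j}\le\sum_{j=1}^n\rho(I_j)\le nb_n.
\end{equation}
Call $J=[\beta,\lambda)$ \emph{$\ee$-thin} if it is a singleton, or if $\lambda$ is a limit ordinal and $\rho([\beta,\gamma))<\ee$ for all $\gamma<\lambda$.

Suppose we are given finitely many $\ee$-thin intervals and $a=(a_i)_{i=1}^d$. We can choose $l_1<\dots<l_d$, with $l_1$ arbitrarily large, and split each given $J$ into consecutive intervals $J_1,\dots,J_d$ so that
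$$V_1\big((J_1\cup\dots\cup J_{i-1})y_{l_i}\big)<\ee,\qquad (J_{i+1}\cup\dots\cup J_d)y_{l_i}=0.$$
Indeed, for a singleton take $J_1=J$ and the other pieces empty. For the other intervals, choose $l_i$ and the nonempty pieces $J_i$ alternately, letting $J_1\cup\dots\cup J_i$ cover $J\cap\supp y_{l_i}$. For $y=\sum_ia_iy_{l_i}$ it follows that
\begin{align}
\|QIy-a_iQIy_{l_i}\|&\le\ee\|a\|_1&&\text{if $I\subset J_i$ is an interval},\label{inside}\\
\Big\|QIy-\sum_{i\in A}a_iQJy_{l_i}\Big\|&\le\ee\|a\|_1&&\text{if $I=\textstyle\bigcup_{i\in A}J_i$ and $A$ is an interval}.\label{across}
\end{align}

(a) Since $\rho(\Gamma)=b_1>0$, there is a least $\lambda$ with $\delta=\rho([0,\lambda))>0$. It is a limit ordinal, and $J=[0,\lambda)$ is $\ee$-thin for every $\ee$. We have $V_1(J_iy_{l_i})\ge V_1(Jy_{l_i})-\ee$. Apply \eqref{inside} to intervals that attain these norms, for the $n$ largest $|a_i|$. This gives $W_n(a)\ge(\delta-\ee)S_n(a)-n\ee\|a\|_1$. Let $\ee\to0$.

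For (b) and (c), fix $\ee>0$. For every $0<\lambda\le\Gamma$ some interval $[\beta,\lambda)$ is $\ee$-thin. Otherwise there would be infinitely many disjoint intervals with $\rho\ge\ee$, which contradicts \eqref{rho} because $b_n\to0$. Starting at $\lambda=\Gamma$ and descending, we obtain a partition $\jj$ of $\Gamma$ into $\ee$-thin intervals. It is finite by well-foundedness.

Split the members of $\jj$ as above. Any interval of $\Gamma$ is a disjoint union of at most five intervals: one union of members of $\jj$, two as in \eqref{across} with $J$ not a singleton, and two as in \eqref{inside}. Decompose in this way each of $n$ disjoint intervals. Up to the errors in \eqref{inside}, the pieces of the last kind contribute to $V_n(y)$ at most $\sum_i|a_i|V_{n_i}(y_{l_i})$, where $\sum n_i\le2n$ and $V_0=0$. In the limit,
$$V_{n_i}(y_{l_i})\to n_ib_{n_i}\le b_1+\dots+b_{n_i}.$$
There are only finitely many patterns of pieces, so we may pass to the limit and obtain
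\begin{equation}\label{basic}
W_n(a)\le\max\sum_j|a|_{G_j}+\max\sum_j|A_ja|_{J^j}+S_{2n}(a\otimes b)+4n\ee\|a\|_1.
\end{equation}
The first maximum is over at most $n$ disjoint intervals $G_j$ that are unions of members of $\jj$. The second is over at most $2n$ pairwise disjoint sets $A_j\times\{J^j\}$ with $J^j\in\jj$.

(b) Take $n=1$ and $a=\one_d$. Finitely many intervals $I$ occur in \eqref{basic}, independently of $d$, and each satisfies $|A\one_d|_I\le|\one_d|_I=o(d)$. Also $S_2(\one_d\otimes b)\le2b_1$. Hence $\limsup_dW_1(\one_d)/d\le4\ee$.

(c) By \eqref{rho}, the first term of \eqref{basic} is at most $C_X\|a\|_pnb_n\le C_XR_n(a\otimes b)$. Again by \eqref{rho}, the $s$-th largest of the numbers $|e_1|_J$, $J\in\jj$, is at most $b_s$. So the second term is at most $C_XR_{2n}(a\otimes b)$. Now use $S_{2n}\le R_{2n}\le2R_n$ and let $\ee\to0$.
\end{proof}

\begin{prop}\label{nol1}
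If neither $X$ nor $F$ admits an $\ell_1$ spreading model, then $Y$ does not admit one.
\end{prop}

\begin{proof}
Otherwise, after a perturbation and a passage to differences, some regular $\by$ generates an $\ell_1$ spreading model. For each $n$,
$$W_n(\one_d)/d\le\min\{W_n(e_1),\ nW_1(\one_d)/d\}.$$
By Lemma \ref{variation}(b) and dominated convergence, $|\one_d|_W=o(d)$. The basis of $F$ is unconditional and $F$ does not contain $\ell_1$, so the sequence $\bu$ of Lemma \ref{split} is weakly null. Hence $|\one_d|_\bu=o(d)$. Therefore $|\one_d|_\by=o(d)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
A bounded lifting of a sequence with an $\ell_1$ spreading model has a subsequence with an $\ell_1$ spreading model. So (1) and (2) exclude each other.

Suppose (1) fails. Let $F$ be the space of \cite{OS}. It admits no $\ell_p$ or $c_0$ spreading model, and in particular its basis is boundedly complete. Take $c_i=(1+i)^{-2}$, let $\Gamma$ be the density of $X$, and let $(\xi_\gamma)$ be dense in the sphere. Then $X$ is a quotient of $Y$, and $Y$ admits no $\ell_1$ spreading model by Proposition \ref{nol1}.

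If $Y$ admits an $\ell_p$ spreading model with $p>1$, or a $c_0$ spreading model, then some regular $\by$ generates one. If $b_1=0$, then $|\cdot|_\by=|\cdot|_\bu$, contrary to the choice of $F$. If $b_1>0$, then Lemma \ref{variation}(a) and \eqref{L} give $|\one_{2^i}|_\by\ge\frac\delta42^i(1+i)^{-2}$ for all $i$. This is also impossible.
\end{proof}

\section{The construction of $F$ and its spreading models}

Let $\|\cdot\|_E$ be a symmetric norm and let $h=(1/n)_{n\ge1}$. Suppose that $\theta>0$ satisfies $\theta\|h\|_E\le\frac12$. We use 1-unconditional norms $(\tau_m)_{m\ge1}$ on $c_{00}$, with $\|x\|_\infty\le\tau_m(x)\le\|x\|_1$, that satisfy
\begin{align}
\tau_m(x)&=\max\Big\{\|x\|_\infty,\ \theta\sup_{k\ge m}\big\|[m,k]M([k,\infty)x)\big\|_E\Big\},\label{tau}\\
M_n(x)&=\frac1n\sup\Big\{\sum_{j=1}^r\tau_{\min I_j}(I_jx):\ r\le n,\ I_1<\dots<I_r\Big\}.\label{mean}
\end{align}
Here $M(x)=(M_n(x))_{n\ge1}$, and the $I_j$ are nonempty finite intervals of $\nn$.

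Such norms exist. Start with $\tau^0_m=\|\cdot\|_\infty$, and obtain $\tau^{s+1}_m$ by inserting the norms $\tau^s$ into the right-hand sides. The iterates increase with $s$. They stay below $\|\cdot\|_1$, because this bound for $\tau^s$ gives $M(x)\le\|x\|_1h$. Their limits solve \eqref{tau} and \eqref{mean}.

Let $F$ be the completion of $c_{00}$ under $\|\cdot\|_F=\tau_1$. Note that $\tau_m$ is nonincreasing in $m$. Each $M_n$ is a 1-unconditional norm, $M_n$ is nonincreasing in $n$, and $M_n(x)\ge\|x\|_F/n$.

\begin{lem}\label{lower}
For every good normalized block sequence $\bx$ in $F$ there is $\delta>0$ such that $|a|_\bx\ge\delta\|a\|_E$ for all $a$.
\end{lem}

\begin{proof}
Pass to a subsequence so that $t_m=\lim_l\tau_m(x_l)$ and $b_n=\lim_lM_n(x_l)$ exist for all $m$ and $n$. Put $\alpha=\inf_mt_m$.

We first show that $\alpha>0$. Among successive intervals that meet $\supp x_l$, all but the first start after $\min\supp x_l$. So \eqref{mean} gives $b_n\le1/n+t_m$ for every $m$, and hence $b_n\le1/n+\alpha$. By \eqref{tau},
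$$1=\tau_1(x_l)\le\tau_m(x_l)+\theta\|[1,m)M(x_l)\|_E.$$
If $\alpha=0$, this gives $1\le t_m+\theta\|h\|_E\le t_m+\frac12$ for all $m$, which is absurd.

Let $a=(a_i)_{i=1}^d$. Choose $l_1<\dots<l_d$ in turn, with $l_1$ arbitrarily large and $\min\supp x_{l_1}\ge d$, so that $\tau_{k_{i-1}+1}(x_{l_i})\ge\alpha/2$. Here $k_0=0$ and $k_i=\max\supp x_{l_i}$. For $x=\sum a_ix_{l_i}$, the intervals $(k_{i-1},k_i]$ show that
$$M_n(x)\ge\frac{\alpha}{2n}S_n(a)\ge\frac\alpha2a_n^*.$$
Taking $m=1$ and $k=d$ in \eqref{tau}, we get $\|x\|_F\ge\frac{\theta\alpha}2\|a\|_E$.
\end{proof}

For the upper estimate we need the operator $Hw=(S_n(w)/n)_{n\ge1}$.

\begin{lem}\label{hardy}
If $E$ is submultiplicative and not equivalent to $\ell_1$, then $\|Hw\|_E\le C'\|w\|_E$ for some $C'$. In particular $\|h\|_E=\|He_1\|_E<\infty$.
\end{lem}

\begin{proof}
Let $C$ be the constant of submultiplicativity and $\phi(n)=C\|\one_n\|_E$. Then $\phi(nm)\le\phi(n)\phi(m)$ and $\phi(n)=o(n)$. So $\phi(n)=O(n^t)$ for some $t<1$. For $w\in c_{00}$,
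$$(Hw)_n=\int_0^1w^*_{\lceil sn\rceil}\,ds\le\sum_{j\ge1}2^{-j}w^*_{\lceil2^{-j}n\rceil}.$$
The sequence $(w^*_{\lceil2^{-j}n\rceil})_n$ is a rearrangement of $\one_{2^j}\otimes|w|$. Hence $C'=\sum_j2^{-j}\phi(2^j)$ works. The general case follows by taking suprema.
\end{proof}

\begin{lem}\label{upper}
Suppose that $E$ is submultiplicative, boundedly complete and not equivalent to $\ell_1$. Then there is $C''$ such that $|a|_\bx\le C''\|a\|_E$ for every good normalized block sequence $\bx$ in $F$.
\end{lem}

\begin{proof}
We may assume that $b_n=\lim_lM_n(x_l)$ exists for all $n$. The sequence $b$ is positive and nonincreasing. For $k\le\min\supp x_l$, \eqref{tau} gives $\theta\|[1,k]M(x_l)\|_E\le1$. Therefore $\theta\|b\|_E\le1$.

Fix $a=(a_i)_{i=1}^d$ and $\eta>0$. By bounded completeness, choose $N$ with
$$2\theta\|a\|_1\|[N,\infty)b\|_E\le\eta.$$
Choose $z_i=x_{l_i}$ in turn, with $l_1$ arbitrarily large and $\min\supp z_1\ge N$. Writing $k_i=\max\supp z_i$, we can arrange that
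\begin{equation}\label{stab}
M_n(z_j)\le2b_n\qquad\text{whenever } i<j \text{ and } n\le k_i.
\end{equation}
Put $x=\sum a_iz_i$. For $k\le k_d$, let $i(k)$ be the least $i$ with $k_i\ge k$. Then
\begin{equation}\label{cut}
[k,\infty)x=a_{i(k)}[k,\infty)z_{i(k)}+x',\qquad x'=\sum_{j>i(k)}a_jz_j,
\end{equation}
and \eqref{stab} applies to all $j>i(k)$ and $n\le k$.

\emph{Step 1.} For every interval $I$ that meets $\supp x$,
\begin{equation}\label{tail}
\tau_N(Ix)\le\max\{|a_i|:Iz_i\ne0\}+\eta.
\end{equation}
The bound is clear for $\|Ix\|_\infty$. For $N\le k\le k_d$, \eqref{cut} and \eqref{stab} give
$$\theta\big\|[N,k]M([k,\infty)Ix)\big\|_E\le|a_{i(k)}|\,\tau_N(Iz_{i(k)})+2\theta\|a\|_1\|[N,\infty)b\|_E.$$
This proves \eqref{tail}.

\emph{Step 2.} For $n\le k\le k_d$ and $x'$ as in \eqref{cut},
\begin{equation}\label{head}
nM_n(x')\le\|x\|_F+2S_n(a\otimes b)+2S_n(a)+d\eta.
\end{equation}
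Take at most $n$ successive intervals, each meeting $\supp x'$. The first contributes at most $\|x\|_F$ to the sum in \eqref{mean}. The others start after $N$, and we divide them into two groups.

The first group consists of those that meet the support of just one $z_j$. If $n_j$ of them meet $\supp z_j$, then by \eqref{stab} they contribute at most
$$|a_j|n_jM_{n_j}(z_j)\le2|a_j|(b_1+\dots+b_{n_j}).$$
Since $\sum n_j\le n$, this group contributes at most $2S_n(a\otimes b)$.

The second group has fewer than $d$ members, and each $\supp z_j$ meets at most two of them. By \eqref{tail}, it contributes at most $2S_n(a)+d\eta$. This proves \eqref{head}.

\emph{Step 3.} By \eqref{cut}, \eqref{head} and $\theta\|h\|_E\le\frac12$, for every $k$ we have
$$\theta\big\|[1,k]M([k,\infty)x)\big\|_E\le\|a\|_\infty+\tfrac12(\|x\|_F+d\eta)+2\theta\|H(a\otimes b)\|_E+2\theta\|Ha\|_E.$$
The right-hand side also bounds $\|x\|_\infty$, so it bounds $\|x\|_F$. Rearranging, and using Lemma \ref{hardy} and $\theta\|b\|_E\le1$, we get
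$$\|x\|_F\le2\|a\|_\infty+d\eta+4C'(C+\theta)\|a\|_E.$$
Since $\eta$ is arbitrary and $\|a\|_\infty\le\|a\|_E/\|e_1\|_E$, the lemma follows.
\end{proof}

\begin{prop}\label{F}
If $E$ is submultiplicative, boundedly complete and not equivalent to $\ell_1$, then $F$ is reflexive and $E$ is its unique spreading model.
\end{prop}

\begin{proof}
By Lemmas \ref{lower} and \ref{upper}, every good normalized block sequence has a spreading model equivalent to $E$. So no block sequence is equivalent to the basis of $c_0$ or $\ell_1$, and $F$ is reflexive by James' theorem \cite{LT}. Every normalized weakly null sequence has a subsequence that is a small perturbation of a block sequence.
\end{proof}

This already answers Argyros' question. Let $1<q<\infty$ and
$$\|a\|_E=\sum_na_n^*\big(n^{1/q}-(n-1)^{1/q}\big).$$
The unit ball of $c_{00}$ in this norm is the convex hull of the vectors $|A|^{-1/q}\sum_{i\in A}\pm e_i$. These are closed under $\otimes$, so $E$ is submultiplicative. It is boundedly complete and is not equivalent to any $\ell_p$ or to $c_0$.

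The converse directions rest on \cite[Proposition 3.2]{AOST}. Given $|\cdot|_n\in SP_w(Y)$, $n\in\nn$, it provides a good seminormalized weakly null sequence $\by$ in $Y$ with $|a|_n\le2^n|a|_\by$ for all $n$ and $a$. Consequently, if $E$ is the unique spreading model of $Y$, there is $C$ such that
\begin{equation}\label{uniform}
|a|_\by\le C\|a\|_E|e_1|_\by\quad\text{for every good weakly null $\by$ in $Y$}.
\end{equation}
Indeed, otherwise we could choose $|\cdot|_n$ and $a^n$ with $|a^n|_n>4^n\|a^n\|_E$, and the resulting $|\cdot|_\by$ would not be dominated by $E$.

\begin{proof}[Proof of Theorem \ref{which}]
Let $E$ be submultiplicative. If $E$ is equivalent to $\ell_1$, take Tsirelson's space \cite[Section 2.e]{LT}. Otherwise apply Proposition \ref{F}.

Conversely, let $E$ be the unique spreading model of $Y$, and let $\by$ be good, normalized and weakly null in $Y$. Given $b=(b_j)_{j=1}^m$, apply \eqref{uniform} to the sequence $(\sum_jb_jy_{lm+j})_l$. This gives $|a\otimes b|_\by\le C\|a\|_E|b|_\by$, and $|\cdot|_\by$ is equivalent to $E$.
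\end{proof}

\section{$X$ is a quotient of a space with a unique spreading model}

Fix $0<\sigma<1$. From now on
$$c_i=(1+i)^42^{-\sigma i},\qquad\theta=\Big(6\sum_{i\ge0}(1+i)c_i\Big)^{-1}.$$
Let $F$ be any 1-unconditional norm with $\|e_k\|_F=1$, and define $L$ as in Section 2. Write $s(w)=(s_i(w))_{i\ge0}$, where $s_i(w)=S_{2^i}(w)$. Define a symmetric norm $E(F)$ by
$$\|w\|_{E(F)}=\|s(w)\|_L.$$
By monotone convergence, this formula also gives the extension of the norm to all sequences.

For $j\in\mathbb Z$ let $(D_ju)_i=u_{i-j}$, where $u_i=0$ for $i<0$. Since $1+|t|\le(1+|j|)(1+|t-j|)$, we have
$$\|D_ju\|_L\le(1+|j|)^2\sup\{c_{i+j}/c_i:\ u_i\ne0,\ i+j\ge0\}\,\|u\|_L.$$
For $j\ge0$ this yields
\begin{gather}
\|D_ju\|_L\le(1+j)^2c_j\|u\|_L,\qquad\|D_{-j}u\|_L\le(1+j)^22^{\sigma j}\|u\|_L,\label{shift}\\
\|D_ju\|_L\le16(1+j)^22^{-\sigma j}\|u\|_L\quad\text{if $u$ vanishes on $[0,j)$}.\label{shift2}
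\end{gather}

\begin{lem}\label{EF}
The norm $E=E(F)$ has the following properties.
\begin{itemize}
\item[(a)] $\theta\|h\|_E\le\frac12$, and $\|\one_n\|_E$ is comparable to $n^{1-\sigma}\log^4(n+1)$.
\item[(b)] $E$ is submultiplicative.
\item[(c)] If $F$ is boundedly complete, so is $E$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Both statements follow from \eqref{L}, since $s_i(h)\le1+i$ and $s_i(\one_n)=\min\{2^i,n\}$.

(b) Let $a,b\in c_{00}$ be nonnegative and nonincreasing. The sum $s_i(a\otimes b)$ is attained on a set that contains $[1,r]\times[1,t]$ whenever it contains $(r,t)$. Every point of this set satisfies $rt\le2^i$. So the set is covered by the rectangles $[2^j,2^{j+1})\times[1,2^{i-j}]$, $0\le j\le i$. Hence
$$s_i(a\otimes b)\le\sum_{j=0}^is_j(a)s_{i-j}(b)\le\sum_{j\le i/2}\big(s_j(a)s_{i-j}(b)+s_j(b)s_{i-j}(a)\big).$$
In other words,
$$s(a\otimes b)\le\sum_{j\ge0}\Big(s_j(a)D_j\big([j,\infty)s(b)\big)+s_j(b)D_j\big([j,\infty)s(a)\big)\Big).$$
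By \eqref{L}, $s_j(a)\le4(1+j)^{-4}2^{\sigma j}\|a\|_E$, and likewise for $b$. Now \eqref{shift2} gives
$$\|a\otimes b\|_E\le128\sum_{j\ge0}(1+j)^{-2}\|a\|_E\|b\|_E.$$

(c) If $\|w\|_E<\infty$, then $w\in c_0$ by (a). So $s([N,\infty)w)$ tends to zero coordinatewise, and it is bounded by $s(w)$. Apply dominated convergence in $L$.
\end{proof}

\begin{prop}\label{fixed}
There are boundedly complete norms $E$ and $F$ such that $E=E(F)$, $F$ is reflexive, and $E$ is the unique spreading model of $F$.
\end{prop}

\begin{proof}
Run the iteration of Section 3, but use the norm $E_s=E(\tau_1^s)$ in place of $E$ when defining $\tau_m^{s+1}$. Since $E(F)$ is monotone in $F$, the norms $\tau_m^s$ and $E_s$ increase with $s$. By Lemma \ref{EF}(a), we still have $\tau_m^s\le\|\cdot\|_1$.

Let $\tau_m=\sup_s\tau_m^s$, $F=\tau_1$ and $E=\sup_sE_s$. All the operations involved commute with increasing suprema. Therefore $E=E(F)$, and $(\tau_m)$ solves \eqref{tau} and \eqref{mean} for this $E$.

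Since $\|\one_n\|_E\to\infty$, Lemma \ref{lower} shows that no block sequence in $F$ is equivalent to the basis of $c_0$. So $F$ is boundedly complete. By Lemma \ref{EF}, $E$ is boundedly complete, submultiplicative and not equivalent to $\ell_1$. Apply Proposition \ref{F}.
\end{proof}

We fix this pair $E,F$ and use $F$ in Definition \ref{defY}.

\begin{prop}\label{Y}
Suppose that $X$ does not contain $\ell_1$ and has $(U_p)$, where $\sigma<1/p'=1-1/p$. Then, for every choice of $(\xi_\gamma)$, $E$ is the unique spreading model of $Y$.
\end{prop}

\begin{proof}
Neither $X$ nor $F$ admits an $\ell_1$ spreading model. So $Y$ does not contain $\ell_1$, by Proposition \ref{nol1}. It remains to show that $|\cdot|_\by$ is equivalent to $E$ for every regular $\by$ with $|e_1|_\by>0$. Take $\bu$ from Lemma \ref{split}. By Proposition \ref{fixed}, $|\cdot|_\bu$ is either zero or equivalent to $E$.

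If $b_1=0$, then $|\cdot|_\by=|\cdot|_\bu$ and we are done. If $b_1>0$, then $|a|_W\ge\delta\|a\|_E$ by Lemma \ref{variation}(a). So it suffices to show that $|\cdot|_W$ is dominated by $E$.

First we check that $\|b\|_E<\infty$. Since $b$ is nonincreasing,
$$s_i(b)\le\sum_{j\le i}2^jb_{2^j}=\sum_{j\le i}W_{2^j}(e_1).$$
By \eqref{shift}, $\|b\|_E\le\sum_j(1+j)^2c_j\,|e_1|_W<\infty$.

Next let $w\in c_0$. Separating the $n$ largest entries and applying H\"older's inequality to the rest, we get
$$R_n(w)\le S_n(w)+n^{1/p'}\|(n,\infty)w^*\|_p.$$
Also $\|(2^m,2^{m+1}]w^*\|_p\le2^{-m/p'}s_m(w)$ for every $m$. Therefore
$$R_{2^i}(w)\le2\sum_{j\ge0}2^{-j/p'}s_{i+j}(w).$$
By \eqref{shift},
$$\|(R_{2^i}(w))_i\|_L\le2\sum_{j\ge0}(1+j)^22^{(\sigma-1/p')j}\,\|w\|_E,$$
and the series converges. Take $w=a\otimes b$. Lemma \ref{variation}(c) and Lemma \ref{EF}(b) show that $|a|_W$ is at most a constant times $\|a\|_E\|b\|_E$.
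\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose (2) holds, and let $Q:Y\to X$ be onto. Then $X$ does not contain $\ell_1$, since $Y$ does not. Let $\bx$ be good and weakly null in $X$ with $|e_1|_\bx\le1$. After discarding finitely many terms, lift it to a sequence bounded by a constant $B$ that depends only on $Q$. Pass to a subsequence whose differences $\by$ are good and weakly null. By suppression unconditionality and \eqref{uniform},
$$|\one_n|_\bx\le\|Q\|\,|\one_n|_\by\le2BC\|Q\|\,\|\one_n\|_E.$$
Thus $\varphi_X(n)=o(n)$, and (1) fails.

Suppose now that (1) fails. We show that $X$ has $(U_p)$ for some $p>1$. The function $\varphi_X$ is nondecreasing. Considering the sequences $(x_{lm+1}+\dots+x_{lm+m})_l$, we see that $\varphi_X(nm)\le\varphi_X(n)\varphi_X(m)$. Since $\varphi_X(n)<n$ for some $n$, it follows that $\varphi_X(n)=O(n^{1/r})$ for some $r>1$.

Fix $1<p<r$ and let $\|a\|_p=1$. For $j\ge1$, the set $A_j=\{i:2^{-j}<|a_i|\le2^{1-j}\}$ has at most $2^{jp}$ elements. So for every good weakly null $\bx$,
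$$|a|_\bx\le\sum_{j\ge1}2^{2-j}\varphi_X(\lfloor2^{jp}\rfloor)\,|e_1|_\bx.$$
The series converges, and so $X$ has $(U_p)$.

Choose $\sigma<1/p'$, let $\Gamma$ be the density of $X$, and let $(\xi_\gamma)$ be dense in the sphere. Then $X$ is a quotient of $Y$, and Proposition \ref{Y} gives (2).

Finally, apply Proposition \ref{Y} to the space $c_0$, with $\Gamma=\omega$ and $(\xi_\gamma)$ the unit vector basis. In this case $V_n=S_n$, so $Y=E$. Hence $E$ is its own unique spreading model. In particular it does not contain $\ell_1$, and being boundedly complete it is reflexive. It contains no $\ell_p$ or $c_0$, because by Lemma \ref{EF}(a) their bases are not equivalent to that of $E$.
\end{proof}

\section{Spreading models containing $\ell_1$}

Our last result shows that in Theorem \ref{all} one cannot require that no spreading model of $Y$ contain $\ell_1$. The example is a non-iterated variant of the norm in \cite[Section 2]{AOST}.

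\begin{prop}\label{sharp}
There is a separable space $X_0$ admitting no $\ell_1$ spreading model such that every space having $X_0$ as a quotient has a spreading model containing $\ell_1$.
\end{prop}

\begin{proof}
Let $X_0$ be the completion of the finitely supported arrays $(x(k,l))_{1\le k\le l}$ under the norm
$$\|x\|=\sup_n\sum_{k\le n}S_k\big((x(k,l))_{l\ge n}\big).$$
We call $l$ the \emph{level} of $(k,l)$. The unit vectors $e_{k,l}$ have norm one.

Suppose that $X_0$ admits an $\ell_1$ spreading model. By taking differences and perturbing, we may assume that it is generated by vectors $x_j$ of norm at most one, supported on successive finite sets of levels. Let $n_j$ be the last level of $x_j$. Passing to a subsequence, assume that $\beta_k=\lim_jS_k(x_j(k,\cdot))$ exists for each $k$ and that
$$\sum_{k\le n_{j-1}}|S_k(x_j(k,\cdot))-\beta_k|\le2^{-j}\qquad(j\ge2).$$
The definition of the norm gives $\sum_k\beta_k\le1$.

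Let $x$ be a sum of $d$ of the $x_j$, and fix $n$. The summands with $n_j<n$ contribute nothing to the $n$-th sum in $\|x\|$. The first remaining one contributes at most $1$. All later ones satisfy $n\le n_{j-1}$, and any $k$ coordinates meet at most $\min\{k,d\}$ of them. Hence
$$\|x\|\le2+\sum_k\min\{k,d\}\beta_k=o(d),$$
a contradiction.

Now let $Q:Y\to X_0$ be onto. We may assume that $Y$ admits no $\ell_1$ spreading model. After rescaling the norm of $Y$, we may also assume that each $e_{k,l}$ has a lifting of norm at most $\frac12$. By Rosenthal's theorem and diagonalization, there are $l_1<l_2<\cdots$ and good weakly null sequences $(y_j^k)_j$ in the unit ball of $Y$ such that
$$Qy_j^k=e_{k,l_{2j}}-e_{k,l_{2j-1}}\quad(j\ge k),\qquad y_j^k=0\quad(j<k).$$
Their spreading models $|\cdot|_k$ satisfy $|\one_d|_k=o(d)$. So we can choose $k_1<k_2<\cdots$ with $\sum_{s<r}|\one_{k_r}|_{k_s}\le2^{-r}k_r$.

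Let $\by$ be a good subsequence of the weakly null sequence $(\sum_r2^{-r}y_j^{k_r})_j$. Let $w_r=2^rk_r^{-1}\sum_{i\in B_r}e_i$, where $B_1<B_2<\cdots$ and $|B_r|=k_r$. Then
$$|w_r|_\by\le\frac{2^r}{k_r}\Big(\sum_{s<r}|\one_{k_r}|_{k_s}+\sum_{s\ge r}2^{-s}k_r\Big)\le3.$$
For $a=\sum_{r\le R}\lambda_rw_r$, take $n=k_R$ in the norm of $X_0$. This gives
$$\|Q\|\,|a|_\by\ge\sum_{r\le R}2^{-r}S_{k_r}(a)\ge\sum_{r\le R}|\lambda_r|.$$
Thus $(w_r)$ spans a copy of $\ell_1$ in the spreading model of $\by$.
\end{proof}

We leave two matters unsettled. Our proofs do not give a reflexive $Y$ when $X$ is reflexive.

\begin{ques}
If $X$ is reflexive, can $Y$ be taken reflexive in Theorems \ref{all} and \ref{main}?
\end{ques}

H.P. Rosenthal asked whether a basis must be equivalent to that of $\ell_p$ or $c_0$ if each of its normalized block bases has a subsequence equivalent to it; see \cite{FPR}. The space $E$ of Theorem \ref{main} refutes the analogous statement for spreading models. It does not settle Rosenthal's question, because our estimates concern only finite sums.

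\begin{ques}
Can the construction of Section 4 be modified so that every normalized block basis of $E$ has a subsequence equivalent to the basis of $E$?
\end{ques}

\end{document}
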